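\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dis}{\mathsf{dis}}
\newcommand{\bu}{\beta_{\mathsf u}}
\newcommand{\bc}{\beta_{\mathsf c}}
\newcommand{\bs}{\beta_{\mathsf s}}
\newcommand{\un}{\mathbf u}
\DeclareMathOperator{\Var}{Var}
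\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sm}{sm}
\DeclareMathOperator{\dv}{div}

\title{Potts dynamics on sparse graphs from high-entropy initializations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At low temperatures, and around its discontinuous phase transition, the Glauber dynamics for the Potts model is exponentially slow from its worst initial state. Blanca, Gheissari and Zhang showed that on the complete graph, suitable product initializations remove this slowdown. On sparse graphs the color proportions no longer form a Markov chain and the dynamics is not monotone, so it has been unclear how to follow it through the saddle points between phases.

We prove that on all sufficiently good spectral expanders, including random regular graphs of large fixed degree $d$, the dynamics from \emph{every} initial state reaches a mixture of the pure phases in $O(n\log n)$ steps. This holds down to temperatures of order $\sqrt d$ times below the critical one, outside small windows around finitely many degenerate temperatures. In particular, the uniformly random initialization mixes in $O(n\log n)$ steps in this low-temperature range, and a tuned product initialization does so at the point of phase coexistence. These results follow from a general theorem for spin systems whose interaction is a positive part of bounded rank plus a part of small norm: if the free energy is a Morse function, then only its local minima can trap the dynamics. The proof bounds the time spent at each entropy level, and needs no approximation of the trajectory near the saddles.
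\end{abstract}

\section{Introduction}

A Markov chain for a multimodal distribution is slow from a worst-case state, since it can be started in the wrong mode. In practice it is started from a random state instead. One then hopes that it leaves the saddle points between the modes quickly and divides its mass correctly among them. A proof has to follow the chain through the region where the landscape is not convex, which is where the usual tools for mixing times give the least information.

Blanca, Gheissari and Zhang~\cite{BGZ} carried this out for the Potts and random-cluster models on the complete graph. They determined which product initializations give fast mixing, including at the discontinuous transition. Their proofs approximate low-dimensional statistics of the chain by explicit processes, to precision $n^{-1/2}$. They point out that the corresponding problem on sparse random graphs appears very difficult, even for the Ising model.

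There has since been much progress on random regular graphs. The Potts Glauber dynamics mixes rapidly from every state in the tree uniqueness regime~\cite{BGPZ}, and is exponentially slow from its worst state beyond it~\cite{CGGRSV}. In the slow regime, fast convergence to one phase is known when the initialization already selects that phase. It may be an extremal state of a monotone chain~\cite{GSi,GSt}, or a state with a macroscopic bias at low enough temperature~\cite{GSS,LS}; see also~\cite{PS}. For unbiased initializations of the Ising model, Gheissari, Perkins and Yap~\cite{GPY} proved an $e^{o(n)}$ bound up to the reconstruction threshold. For $q\ge3$ colors, we know of no polynomial bound for the Glauber dynamics on a sparse random graph from the uniform initialization beyond uniqueness, or from any product initialization at phase coexistence.

In this paper we prove bounds of order $n\log n$ in both situations. They come from a description of the dynamics from all initial states, which holds for a large class of spin systems.

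\subsection{Main results}

Fix $q\ge3$, and let $G$ be a $d$-regular graph on $[n]$ with adjacency matrix $A$. The Potts measure on $\Omega=[q]^n$ is
\[
\pi_\beta(\sigma)\propto\exp\Big(\frac{\beta}{d}\sum_{uv\in E(G)}\mathbf 1\{\sigma_u=\sigma_v\}\Big).
\]
With this scaling the critical values of $\beta$ are of order one. We always take $\beta\ge1$. A step of the Glauber dynamics $P$ resamples the color of a uniformly chosen vertex from its conditional law. We write $S(\sigma)\in\R^q$ for the vector of color proportions, and
\[
\lambda=\big\|d^{-1}A-n^{-1}\mathbf 1\mathbf 1^{T}\big\|
\]
for the normalized second eigenvalue of $G$.

The mean-field phase diagram can be read from the functions
\begin{equation}\label{eq:bl}
b_\ell(t)=\ell t+\frac{qt}{e^t-1},\qquad t>0,\quad 1\le \ell<q .
\end{equation}
Ordered phases become metastable at $\bu=\min_t b_1(t)$ and dominant at $\bc=\frac{2(q-1)}{q-2}\log(q-1)$. The disordered phase loses stability at $\bs=q$. One has $\bu<\bc<\bs$. The mean-field landscape has a degenerate critical point exactly when $\beta$ lies in the finite set
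\[
\cB_q=\{q\}\cup\{\textstyle\min_t b_\ell(t):1\le \ell<q/2\}\subset[\bu,\bs],
\]
which does not contain $\bc$ (Lemma~\ref{lem:mf}). For $\beta\in(\bu,\bs)$, the saddle between the disordered phase and an ordered one has majority proportion $m_*=e^{t_*}/(e^{t_*}+q-1)$, where $t_*$ is the smaller root of $b_1(t)=\beta$.

We use the initializations of~\cite{BGZ}. For $m\in[1/q,1]$, the law $\hat\nu(m)$ first picks a color uniformly. Each vertex then independently takes that color with probability $m$, and otherwise takes a uniform one of the remaining colors. Thus $\hat\nu(1/q)$ is the uniform distribution on $\Omega$. An initialization \emph{mixes in $O(n\log n)$ steps} if every fixed total-variation distance to stationarity is attained in $O(n\log n)$ steps. It is \emph{exponentially slow} if this distance is $1-o(1)$ for $e^{\Omega(n)}$ steps.

On random $d$-regular graphs the order--disorder transition occurs at~\cite{GSVY}
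\[
\bc(d)=d\log\frac{q-2}{(q-1)^{1-2/d}-1},
\]
which tends to $\bc$ as $d\to\infty$.

\begin{theorem}\label{thm:rrg}
For every $q\ge3$ and $\delta>0$ there are $d_0$ and $c_0>0$ such that, for fixed $d\ge d_0$ and fixed $\beta$, the following holds with probability $1-o(1)$ over a uniformly random $d$-regular graph $G$.
\begin{enumerate}
\item If $\beta<\bc(d)$, the uniform initialization mixes in $O(n\log n)$ steps.
\item If $\beta=\bc(d)$, there is $m_G$ within $\delta$ of $m_*$ such that $\hat\nu(m_G)$ mixes in $O(n\log n)$ steps.
\item If $\bc(d)<\beta\le\bs-\delta$, the uniform initialization is exponentially slow.
\item If $\bs+\delta\le\beta\le c_0\sqrt d$, the uniform initialization mixes in $O(n\log n)$ steps.
\end{enumerate}
\end{theorem}

In items 2 and 4 the chain has to choose between phases at a saddle point. Both items follow from the next theorem, which applies to deterministic graphs and to every initial state.

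\begin{theorem}\label{thm:expander}
For every $q\ge3$ and $\delta>0$ there is $\eps_0>0$ such that the following holds whenever $\dist(\beta,\cB_q)\ge\delta$ and $\beta\lambda\le\eps_0$. There are disjoint sets of configurations, called phases, each of the form $\{|S-s|\le r\}$. They consist of a disordered phase $\Omega_\dis$ if $\beta<\bs$, and $q$ ordered phases $\Omega_1,\dots,\Omega_q$ if $\beta>\bu$. Color permutations fix the former and permute the latter transitively. For every $x\in\Omega$ there is a probability vector $w(x)$ such that, for all $t\le e^{cn}$,
\begin{equation}\label{eq:main}
\Big\|P^t(x,\cdot)-\sum_i w_i(x)\,\pi_\beta(\cdot\mid\Omega_i)\Big\|_\TV\le Ce^{-ct/(n\log n)}+e^{-cn}.
\end{equation}
Here $n$ is large, and $C,c>0$ depend only on $q$, $\delta$ and $\beta$.
\end{theorem}

The behavior of an initialization is therefore determined by the weights it gives to the phases. For product initializations we obtain the following counterpart of the Potts theorem of~\cite{BGZ}.

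\begin{theorem}\label{thm:product}
Under the hypotheses of Theorem~\ref{thm:expander}, with $\eps_0$ decreased if necessary, $\hat\nu(m)$ mixes in $O(n\log n)$ steps whenever
\begin{enumerate}
\item $\beta\in(\bu,\bc-\delta]$ and $m\le m_*-\delta$;
\item $\beta\in(\bu,\bs)$ and $m=m_G+o(n^{-1/2})$, for a number $m_G=m_G(\beta)$ within $\delta$ of $m_*$;
\item $\beta\in[\bc+\delta,\bs)$ and $m\ge m_*+\delta$;
\item $\beta>\bs$ and $m$ is arbitrary.
\end{enumerate}
Item 4 holds for every initial law invariant under color permutations. Conversely, in the temperature ranges of items 1 and 3, $\hat\nu(m)$ is exponentially slow if $m$ is at distance at least $\delta$ from $m_*$ on the other side.
\end{theorem}

In particular, item 4 covers a quench from the Potts measure at any other temperature.

\begin{remark}
The results have three limitations. The degree must be large in terms of $q$. Nothing is claimed for $\beta\gg1/\lambda$. Finally, the threshold in $m$ is located only up to $\delta$, and $m_G$ is obtained by continuity, whereas on the complete graph~\cite{BGZ} identifies it to precision $n^{-1/2}$.
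\end{remark}

\subsection{General systems of approximately low rank}

Encode $\sigma\in[q]^n$ by $X=X(\sigma)\in\R^{nq}$, whose block $X_v$ is the coordinate vector $e_{\sigma_v}$. Consider a measure
\begin{equation}\label{eq:model}
\pi(\sigma)\propto\exp\Big(\frac n2|M(\sigma)|^2+H(\sigma)\Big),\qquad M=\frac1n\sum_v\xi_v(\sigma_v),\qquad H=\frac12\langle X,RX\rangle+\langle h,X\rangle ,
\end{equation}
where $\xi_v:[q]\to\R^k$, the matrix $R$ is symmetric, and now $q\ge2$. We assume that $\|R\|\le\frac12$, that $|\xi_v|\le L$, and that changing one spin changes $H$ by at most $L$. This class contains Potts models on good expanders, block models, and Hopfield networks with a bounded number of patterns. Its \emph{free energy} is
\[
F(y)=\frac12|y|^2-\frac1n\log\sum_\sigma e^{n\langle y,M(\sigma)\rangle+H(\sigma)},\qquad y\in\R^k .
\]
The \emph{mean-field free energy} $F_0$ is the same function with $R$ replaced by $0$. It is an explicit sum over sites.

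\begin{definition}\label{def:morse}
Let $\eta\in(0,1)$. A critical point $y_*$ of $F$ is a \emph{well} if $\nabla^2F\succeq\eta I$ on the closed ball $B(y_*,\eta)$. It is a \emph{saddle} if there is a unit vector $e$ with $\partial_e^2F\le-\eta$ on that ball. We say that $F$ is \emph{$\eta$-Morse} if its set $\mathcal Y$ of critical points has at most $1/\eta$ elements, each a well or a saddle, and $|\nabla F(y)|\ge\eta\dist(y,\mathcal Y)$ for all $y$.
\end{definition}

The phase of a well $y_i$ is $\Omega_i=\{\sigma:|M(\sigma)-y_i|\le\eta/2\}$. Distinct wells are more than $\eta$ apart, so their phases are disjoint.

\begin{theorem}\label{thm:general}
If $F$ is $\eta$-Morse, then the Glauber dynamics for $\pi$ satisfies \eqref{eq:main}, with $\pi$ in place of $\pi_\beta$ and the sum taken over the wells. The constants, and the lower bound on $n$, depend only on $q,k,L,\eta$.

If instead $F_0$ is $\eta$-Morse and $\|R\|$ is small enough in terms of $q,k,L,\eta$, then $F$ is $\eta'$-Morse for some $\eta'=\eta'(q,k,L,\eta)>0$, and its wells correspond bijectively to those of $F_0$.
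\end{theorem}

For Ising models of approximately low rank, Koehler, Lee and Risteski~\cite{KLR} gave sampling algorithms. Koehler, Lee and Vuong~\cite{KLV} proved a higher-order spectral gap, and deduced fast mixing from initializations built out of samples of $\pi$. Theorem~\ref{thm:general} needs no information about $\pi$ in the initialization, and it identifies the slow modes as the wells of $F$. It is an analogue for Glauber dynamics of the fact that noisy gradient descent escapes strict saddles~\cite{GHJY}.

\subsection{Proof outlines}

On a graph of fixed degree, the drift of $S$ agrees with the mean-field drift only up to an error of order $\lambda$. This error does not vanish with $n$, and it exceeds the true drift in a macroscopic neighborhood of each saddle. We therefore work with functional inequalities, in three steps.

\emph{Decomposition.} A Gaussian transform writes $\pi$ as a mixture of measures $\pi_y$, where $y$ has density proportional to $e^{-nF}$. Each $\pi_y$ satisfies a log-Sobolev inequality, by the argument of Bauerschmidt and Bodineau~\cite{BB}. This transfers $k$-dimensional inequalities for $e^{-nF}$ to the spin system. The decomposition is the one used in~\cite{KLR}, and related reductions appear in~\cite{BBD1,BBD2}.

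\emph{Wells.} Near a well $F$ is strongly convex, which gives $O(n\log n)$ mixing within its phase. Integration by parts, as in the Lyapunov method of~\cite{MS}, shows that the chain killed on reaching the wells has Dirichlet eigenvalue of order $1/n$. This alone gives a hitting time of $O(n^2)$, because a point mass has relative entropy of order $n$. A global log-Sobolev inequality cannot improve this, since at a saddle entropy is dissipated only at a constant rate per sweep of $n$ steps.

\emph{Entropy levels.} The main new point is that dissipation is slow only at finitely many entropy levels, the critical values of $nF$ up to an additive constant. Consider a density that is roughly equal to $e^z$ on its support. We show that its Dirichlet energy is at least of the order of the distance from $z$ to the nearest critical level, up to an error $O(\log n)$ (Lemma~\ref{lem:levels}). This holds on both sides of each critical level. Above it, the density is concentrated more tightly than local equilibrium allows. Below it, the density must sit where $\nabla F$ is large. Applying this to the level sets of the Green function bounds the hitting time by $n$ times a harmonic sum. The argument resembles the spectral profile method~\cite{GMT}, but our profile is not monotone in the level.

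\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:escape}, $\pi$ is as in \eqref{eq:model}. Constants $C,c>0$ depend only on $q,k,L,\eta$ and may change from line to line, and $n$ is large. Write $\sigma^{v,a}$ for $\sigma$ with the spin at $v$ set to $a$, and put
\[
\Gamma f(\sigma)=\sum_{v,a}\big(f(\sigma^{v,a})-f(\sigma)\big)^2,\qquad \cE(f,f')=n\,\pi\big(f\,(I-P)f'\big),\qquad \cE(f)=\cE(f,f).
\]
Changing one spin changes $\log\pi$ by at most $C$. Hence
\begin{equation}\label{eq:rates}
\cE(f)=\sum_v\pi(\Var_vf)\ge c\,\pi(\Gamma f),\qquad \min_\sigma\pi(\sigma)\ge e^{-Cn},
\end{equation}
where $\Var_v$ is the variance conditional on all spins but $v$.

We use two classical facts; see~\cite{BGL}. If $\kappa\propto e^{-W}$ on a convex subset of Euclidean space and $\nabla^2W\succeq\alpha I$ there, then
\begin{equation}\label{eq:BE}
\Var_\kappa g\le\alpha^{-1}\kappa(|\nabla g|^2),\qquad \Ent_\kappa g^2\le2\alpha^{-1}\kappa(|\nabla g|^2).
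\end{equation}
If $\int_{\R^k}\psi^2\,dy=1$, then
\begin{equation}\label{eq:euclid}
\int\psi^2\log\psi^2\,dy\le\frac k2\log\Big(C_k\int|\nabla\psi|^2dy\Big).
\end{equation}
We also use the consequence of Jensen's inequality
\begin{equation}\label{eq:supp}
\Ent_\nu f^2\ge\nu(f^2)\log\frac1{\nu(f\ne0)}.
\end{equation}

\subsection{Tilted measures}

\begin{lemma}\label{lem:tilt}
Let $\nu$ have full support on $\Omega$, let $T:\Omega\to\R^m$, and let $\nu_z\propto e^{\langle z,T\rangle}\nu$. Suppose that $\Cov_{\nu_z}(T)\preceq\alpha I$ for all $z$. Then for $f\not\equiv0$ the function $g(z)=\nu_z(f^2)^{1/2}$ satisfies $|\nabla g(z)|^2\le\frac\alpha2\Ent_{\nu_z}f^2$.
\end{lemma}

\begin{proof}
Let $\nu'=f^2\nu_z/g^2$ and $\mu=\nu'(T)-\nu_z(T)$, so that $\nabla g=g\mu/2$. The covariance bound gives $\log\nu_z(e^{\langle u,T-\nu_z(T)\rangle})\le\alpha|u|^2/2$ for all $u$. By the variational formula for entropy,
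\[
\langle u,\mu\rangle\le g^{-2}\Ent_{\nu_z}f^2+\alpha|u|^2/2 .
\]
Take $u=\mu/\alpha$.
\end{proof}

For $z\in\R^{nq}$, let $\nu^z\propto\exp(\frac12\langle X,RX\rangle+\langle z,X\rangle)$, and let $p^z\propto e^{\langle z,X\rangle}$ be the corresponding product measure. The next lemma is the argument of~\cite{BB}, adapted to $q$ spins.

\begin{lemma}\label{lem:BB}
Let $\eps=\|R\|\le\frac12$. For every $z$ there is a random $\zeta\in\R^{nq}$ with $\nu^z=\E\,p^{z+\zeta}$ and $\E|\zeta|^2\le3q\eps n$, such that for every $a\in\R^{nq}$,
\begin{equation}\label{eq:var}
\E\Var_{p^{z+\zeta}}\langle a,X\rangle\le\Var_{\nu^z}\langle a,X\rangle\le\frac1{1-\eps}\,\E\Var_{p^{z+\zeta}}\langle a,X\rangle\le|a|^2 .
\end{equation}
Moreover, $\Ent_{\nu^z}f^2\le16\,\nu^z(\Gamma f)$ for every $f$.
\end{lemma}

\begin{proof}
Since $|X|^2=n$, we may replace $R$ by $Q=R+\eps I$, for which $0\preceq Q\preceq2\eps I$. Draw $\sigma\sim\nu^z$, then $\omega\sim\mathcal N(Q^{1/2}X,I)$, and set $\zeta=Q^{1/2}\omega$. Given $\omega$, the law of $\sigma$ is $p^{z+\zeta}$. Also
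\[
\E|\zeta|^2=\E|QX|^2+\operatorname{tr}Q\le4\eps^2n+2\eps qn\le3q\eps n .
\]
Under any product measure, the covariance matrix $\Sigma$ of $X$ satisfies $\Sigma\preceq\frac12I$. The negative log-density of $\omega$ has Hessian $I-Q^{1/2}\Sigma Q^{1/2}\succeq(1-\eps)I$, so \eqref{eq:BE} applies to it.

The gradient in $\omega$ of $p^{z+\zeta}(\langle a,X\rangle)$ is $Q^{1/2}\Sigma a$, whose squared norm is at most $\eps\langle a,\Sigma a\rangle$. The law of total variance now gives \eqref{eq:var}. Similarly, apply the chain rule for entropy, \eqref{eq:BE}, and Lemma~\ref{lem:tilt} with $T=Q^{1/2}X$ and $\alpha=\eps$. This gives
\[
\Ent_{\nu^z}f^2\le\Big(1+\frac{\eps}{1-\eps}\Big)\E\Ent_{p^{z+\zeta}}f^2 .
\]

It remains to show that $\Ent_pf^2\le8\,p(\Gamma f)$ for product measures $p$. By tensorization it suffices to treat one site, and we may assume $f\ge0$ and $f\not\equiv0$. Let $o=\max f-\min f$. Then
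\[
\Ent_pf^2\le\frac{\Var_pf^2}{p(f^2)}\le\frac{p\big((f-p(f))^2(f+p(f))^2\big)}{p(f^2)}\le4o^2,
\]
and $o^2\le2\,\Gamma f$ pointwise.
\end{proof}

\subsection{Decomposition along the order parameter}

Draw $\sigma\sim\pi$ and then $Y\sim\mathcal N(M(\sigma),I/n)$. Expanding the square shows that $Y$ has density $\rho\propto e^{-nF}$. Given $Y=y$, the law of $\sigma$ is
\[
\pi_y(\sigma)\propto e^{n\langle y,M(\sigma)\rangle+H(\sigma)},
\]
which is of the form $\nu^z$. Differentiating $F$ and using \eqref{eq:var}, we get
\begin{equation}\label{eq:derivs}
\nabla F(y)=y-\pi_y(M),\qquad \nabla^2F(y)=I-n\Cov_{\pi_y}(M),\qquad n\Cov_{\pi_y}(M)\preceq qL^2I .
\end{equation}
In particular $|\nabla F(y)-y|\le L$ and $\|\nabla^2F\|\le C$.

For $f\not\equiv0$ we write, throughout, $g(y)=\pi_y(f^2)^{1/2}$. This function is smooth and positive, and it is bounded together with its gradient. Lemma~\ref{lem:tilt} with $T=nM$ and Lemma~\ref{lem:BB} give
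\begin{equation}\label{eq:transfer}
\frac1n|\nabla g(y)|^2+\Ent_{\pi_y}f^2\le C\,\pi_y(\Gamma f).
\end{equation}
Integrating against $\rho$ and using \eqref{eq:rates},
\begin{equation}\label{eq:transfer2}
\frac1n\int|\nabla g|^2d\rho+\int\Ent_{\pi_y}f^2\,d\rho\le C\cE(f).
\end{equation}

\section{Quasi-equilibrating within a well}\label{sec:well}

Fix a well $y_i$. In this section we assume nothing about the other critical points. Let $B=B(y_i,\eta)$, and set
\[
\tilde\pi_i=\frac1{\rho(B)}\int_B\pi_y\,\rho(dy),\qquad \pi^i=\pi(\cdot\mid\Omega_i).
\]

\begin{lemma}\label{lem:well}
The following hold.
\begin{enumerate}
\item $\Ent_{\tilde\pi_i}f^2\le C\,\tilde\pi_i(\Gamma f)$ for all $f$.
\item For every fixed $r>0$, we have $\tilde\pi_i(|M-y_i|>r)\le e^{-c(r)n}$.
\item If $\sigma$ is within one spin change of $\Omega_i$, then $\tilde\pi_i(\sigma)=(1-O(e^{-cn}))\,\p(\sigma)/\rho(B)$.
\end{enumerate}
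Consequently $\|\tilde\pi_i-\pi^i\|_\TV\le e^{-cn}$.
\end{lemma}

\begin{proof}
Item 1 follows from the chain rule for entropy, \eqref{eq:BE} for $\rho(\cdot\mid B)$ with $\alpha=\eta n$, and \eqref{eq:transfer}.

For item 2, note that on $B$ the difference $F(y)-F(y_i)$ lies between $\frac\eta2|y-y_i|^2$ and $C|y-y_i|^2$. For any fixed $r'>0$, it follows that $\rho(\cdot\mid B)$ gives exponentially small mass to $\{|y-y_i|>r'\}$. If $|y-y_i|\le r'$, then $|\pi_y(M)-y_i|\le Cr'$ by \eqref{eq:derivs}. The covariance bound in \eqref{eq:derivs} holds for all $y$, so under $\pi_y$ the vector $M$ is sub-Gaussian with variance proxy $C/n$. Take $r'$ small in terms of $r$.

Item 3 holds because $\tilde\pi_i(\sigma)=\pi(\sigma)\Pp(Y\in B\mid\sigma)/\rho(B)$. The last assertion follows from items 2 and 3.
\end{proof}

Let $\tau_i$ be the first time at which the Glauber dynamics is outside $\Omega_i$.

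\begin{lemma}\label{lem:quasi}
There is $c_1>0$ such that for all $x\in\Omega$ and $t\ge0$,
\begin{align}
\|P^t(x,\cdot)-\pi^i\|_\TV&\le\Pp_x(\tau_i\le t)+C\sqrt n\,e^{-ct/n}+(t+1)e^{-c_1n},\label{eq:quasi}\\
\Pp_{\tilde\pi_i}(\tau_i\le t)&\le2(t+1)e^{-c_1n}.\label{eq:stay}
\end{align}
\end{lemma}

\begin{proof}
Let $\tilde P$ be the Glauber dynamics for $\tilde\pi_i$. For $y\in B$, changing one spin changes $\log\pi_y$ by at most $C$. The same is then true of $\log\tilde\pi_i$, so \eqref{eq:rates} holds for $\tilde\pi_i$. Let $\phi$ be a density with respect to $\tilde\pi_i$. By convexity of entropy, the inequality $\Ent\phi\ge\Var\sqrt\phi$ at each site, and Lemma~\ref{lem:well}(1),
\[
\Ent_{\tilde\pi_i}(\tilde P\phi)\le\Ent_{\tilde\pi_i}\phi-\frac1n\sum_v\tilde\pi_i\big(\Var_v\sqrt\phi\big)\le\Big(1-\frac cn\Big)\Ent_{\tilde\pi_i}\phi .
\]
A point mass has relative entropy at most $Cn$. Pinsker's inequality thus gives
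\[
\|\tilde P^t(x,\cdot)-\tilde\pi_i\|_\TV\le C\sqrt ne^{-ct/n}.
\]

By Lemma~\ref{lem:well}(3), $\|P(x,\cdot)-\tilde P(x,\cdot)\|_\TV\le e^{-cn}$ for $x\in\Omega_i$. So the two chains can be coupled to agree up to time $t\wedge\tau_i$, except with probability $te^{-cn}$. This gives \eqref{eq:quasi}. It also gives \eqref{eq:stay}, by stationarity of $\tilde\pi_i$ for $\tilde P$ and Lemma~\ref{lem:well}(2).
\end{proof}

Define the \emph{core} of the well by
\[
\cC_i=\big\{x:\Pp_x(\tau_i\le e^{c_1n/4})\le e^{-c_1n/4}\big\}\subset\Omega_i .
\]
By \eqref{eq:stay} and Markov's inequality,
\begin{equation}\label{eq:core}
\tilde\pi_i(\Omega\setminus\cC_i)\le e^{-c_1n/4}.
\end{equation}

\section{Escaping the saddle points}\label{sec:escape}

Assume now that $F$ is $\eta$-Morse. Its global minimizer is a well, so there is at least one core. Let $D$ be the complement of the union of the cores, and let $\tau$ be the first time at which the dynamics is outside $D$. This section proves the following.

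\begin{proposition}\label{prop:hit}
For every $x\in\Omega$, we have $\E_x\tau\le Cn\log n$.
\end{proposition}

\subsection{A constant rate of escape}

Suppose that $\pi(f^2)=1$. Then $g^2\rho$ is a probability density on $\R^k$, and we write $\langle\cdot\rangle$ for expectation under it. Let $V$ be a smooth vector field with bounded derivative. Integration by parts gives
\[
\big\langle n\,V\cdot\nabla F-\dv V\big\rangle=2\int g\,V\cdot\nabla g\,d\rho\le n\langle|V|^2\rangle+\frac1n\int|\nabla g|^2d\rho .
\]
By \eqref{eq:transfer2}, therefore,
\begin{equation}\label{eq:ibp}
\big\langle n\,V\cdot\nabla F-n|V|^2-\dv V\big\rangle\le C\cE(f).
\end{equation}
Taking $V=\frac12\nabla F$ yields
\begin{equation}\label{eq:grad}
n\big\langle|\nabla F|^2\big\rangle\le C(\cE(f)+1).
\end{equation}

\begin{lemma}\label{lem:dirichlet}
If $f$ is supported in $D$, then $\cE(f)\ge c\,\pi(f^2)$.
\end{lemma}

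\begin{proof}
Let $\pi(f^2)=1$ and suppose that $\cE(f)\le1$. We bound the mass of $g^2\rho$ in three kinds of regions.

At distance more than $\eta/2$ from $\mathcal Y$ we have $|\nabla F|\ge\eta^2/2$. By \eqref{eq:grad}, this region has mass at most $C/n$.

Next let $y_*$ be a saddle with direction $e$. Take a smooth $\chi:\R^k\to[0,1]$ that equals $1$ on $B(y_*,\eta/2)$, is supported in $B(y_*,\eta)$, and has $|\nabla\chi|\le C$. For $V=\frac12\chi\,(\partial_eF)\,e$ we have
\[
V\cdot\nabla F-|V|^2=\Big(\frac\chi2-\frac{\chi^2}4\Big)(\partial_eF)^2\ge0,\qquad -\dv V\ge\frac\eta2\chi-C|\nabla F| .
\]
By \eqref{eq:ibp}, \eqref{eq:grad} and Cauchy--Schwarz, $B(y_*,\eta/2)$ has mass at most $C\cE(f)+Cn^{-1/2}$.

Finally let $y_i$ be a well and $B=B(y_i,\eta)$. The mass of $B$ is $\rho(B)\tilde\pi_i(f^2)$. Since $f$ vanishes on $\cC_i$, we can combine \eqref{eq:supp}, \eqref{eq:core} and Lemma~\ref{lem:well}(1) to get
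\[
\rho(B)\tilde\pi_i(f^2)\le\frac Cn\rho(B)\tilde\pi_i(\Gamma f)\le\frac Cn\pi(\Gamma f)\le\frac Cn .
\]

These regions cover $\R^k$, and there are at most $1/\eta$ critical points. Hence $1\le C\cE(f)+Cn^{-1/2}$.
\end{proof}

\subsection{Faster escape away from the critical levels}

Let $U=-\log\rho$, which equals $nF$ up to an additive constant. The set of \emph{critical levels} is $\cU=\{U(y):y\in\mathcal Y\}$.

\begin{lemma}\label{lem:levels}
Let $\pi(f^2)=1$ and $z=\log\max f^2$. Then
\[
\dist(z,\cU)\le C\big(\cE(f)+\log n\big)+\big(z-\Ent_\pi f^2\big).
\]
\end{lemma}

\begin{proof}
The Hessian of $F$ is bounded and $F$ is $\eta$-Morse, so
\[
\dist(U(y),\cU)\le Cn\dist(y,\mathcal Y)^2\le Cn|\nabla F(y)|^2 .
\]
By \eqref{eq:grad}, $\langle\dist(U,\cU)\rangle\le C(\cE(f)+1)$. It therefore suffices to bound
\[
\langle|U-z|\rangle=2\langle(U-z)_+\rangle+\langle z-U\rangle .
\]
Put $\psi=g\sqrt\rho$, so that $\log g^2=\log\psi^2+U$.

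For the first term, $g^2\le e^z$ implies $U-z\le-\log\psi^2$. For all $a>0$ and $y\in\R^k$ we have $a\log_+(1/a)\le a|y|^2+e^{-|y|^2}$. Using also $|y|\le|\nabla F(y)|+L$ and \eqref{eq:grad}, we get
\[
\langle(U-z)_+\rangle\le\langle|y|^2\rangle+C\le C(\cE(f)+1).
\]

For the second term, the chain rule for entropy and \eqref{eq:transfer2} give
\[
\Ent_\pi f^2=\int\Ent_{\pi_y}f^2\,d\rho+\langle\log g^2\rangle\le C\cE(f)+\langle\log\psi^2\rangle+\langle U\rangle .
\]
Now $\nabla\psi=(\nabla g-\frac n2g\nabla F)\sqrt\rho$. By \eqref{eq:transfer2} and \eqref{eq:grad}, $\int|\nabla\psi|^2dy\le Cn(\cE(f)+1)$. Then \eqref{eq:euclid} gives $\langle\log\psi^2\rangle\le C(\cE(f)+\log n)$. Hence
\[
\langle z-U\rangle\le z-\Ent_\pi f^2+C(\cE(f)+\log n).\qedhere
\]
\end{proof}

\subsection{Level sets of the Green function}

\begin{proof}[Proof of Proposition~\ref{prop:hit}]
Fix $x\in D$, and define
\[
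u(\sigma)=\frac{\E_x\#\{t<\tau:\sigma_t=\sigma\}}{n\,\pi(\sigma)} .
\]
Then $u$ is nonnegative and supported in $D$, and $\E_x\tau=n\,\pi(u)$. By reversibility, $(I-P)u=\mathbf 1_x/(n\pi(x))$ on $D$. Thus $\cE(u,\phi)=\phi(x)$ for every $\phi$ supported in $D$. For $j\in\mathbb Z$ set
\[
a_j=2^j\pi(u\ge2^j),\qquad f_j=\min\{(u-2^j)_+,\,2^j\}.
\]
We have $\pi(u)\le1+2\sum_{j\ge0}a_j$, so it suffices to show that this sum is $O(\log n)$.

The function $f_j$ is a nondecreasing $1$-Lipschitz function of $u$, and it is supported in $D$. Therefore
\begin{equation}\label{eq:trunc}
\cE(f_j)\le\cE(u,f_j)=f_j(x)\le2^j,\qquad 2^{j-1}a_{j+1}\le\pi(f_j^2)\le2^ja_j .
\end{equation}
If $a_{j+1}>0$, it follows that $\cE(f_j)/\pi(f_j^2)\le2/a_{j+1}$. By Lemma~\ref{lem:dirichlet}, $a_j\le C$ for all $j$. Since $\min\pi\ge e^{-Cn}$, this also forces $a_j=0$ for $j>Cn$.

Now take $j\ge0$ with $a_{j+1}\ge1/n$, and let $f=f_j/\pi(f_j^2)^{1/2}$. As $\max f_j=2^j$, the number $z=\log\max f^2$ satisfies, by \eqref{eq:trunc},
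\[
j\log2-C\le z\le j\log2+\log(2n).
\]
The support of $f$ has measure at most $2^{-j}a_j$, so \eqref{eq:supp} gives $\Ent_\pi f^2\ge j\log2-C$. Lemma~\ref{lem:levels} now yields
\[
\Delta_j:=\dist(j\log2,\cU)\le C_1\Big(\frac1{a_{j+1}}+\log n\Big).
\]

Hence every $0\le j\le Cn$ satisfies at least one of the following:
\[
a_{j+1}<\frac1n,\qquad\quad \Delta_j<2C_1\log n,\qquad\quad a_{j+1}\le\frac{2C_1}{\Delta_j}\ \text{ and }\ \Delta_j\ge1 .
\]
Indices of the first kind contribute $O(1)$ to the sum. Since $|\cU|\le1/\eta$, there are $O(\log n)$ indices of the second kind, and each contributes at most $C$. Those of the third kind contribute at most $|\cU|$ harmonic sums of length $O(n)$, which is again $O(\log n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

We first record how $F$ depends on $R$.

\begin{lemma}\label{lem:C2}
With $\eps=\|R\|$, we have $|\nabla F-\nabla F_0|+\|\nabla^2F-\nabla^2F_0\|\le C\sqrt\eps$ on $\R^k$. The third derivatives of $F_0$ are bounded by $C$. Here $C$ depends only on $q,k,L$.
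\end{lemma}

\begin{proof}
Write $\pi_y=\nu^z=\E\,p^{z+\zeta}$ as in Lemma~\ref{lem:BB}. Then $\pi_y(M)$ is the average over $v$ and $\zeta$ of the mean of $\xi_v$ under $p^{z+\zeta}$. By \eqref{eq:var}, $n\Cov_{\pi_y}(M)$ is within $C\eps$ of the corresponding average of covariances. Setting $\zeta=0$ in these averages gives the terms in \eqref{eq:derivs} for $F_0$. The single-site means and covariances are $C$-Lipschitz in $\zeta_v$, and $\frac1n\sum_v\E|\zeta_v|\le\sqrt{3q\eps}$. This proves the first claim. The third derivatives of $F_0$ are averages of third cumulants of the bounded vectors $\xi_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that $F$ is $\eta$-Morse, and let $w_i(x)=\Pp_x(\sigma_\tau\in\cC_i)$. Proposition~\ref{prop:hit} is uniform in $x$. Markov's inequality and the Markov property therefore give
\[
\Pp_x(\tau>t/2)\le Ce^{-ct/(n\log n)} .
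\]
On $\{\tau\le t/2\}$, apply \eqref{eq:quasi} at the state $\sigma_\tau$, for the remaining $t-\tau\ge t/2$ steps. By the definition of the cores, if $t\le e^{c_1n/4}$ the resulting error is at most $C\sqrt ne^{-ct/n}+e^{-cn}$. This proves \eqref{eq:main} when $t$ exceeds a large constant times $n\log n$. For smaller $t$ it holds after increasing $C$.

Suppose instead that $F_0$ is $\eta$-Morse, with critical set $\mathcal Y_0$. For $y_*\in\mathcal Y_0$, the gradient condition implies that all eigenvalues of $J=\nabla^2F_0(y_*)$ have modulus at least $\eta$. Choose $r>0$, independent of $y_*$, so that $\|\nabla^2F_0-J\|\le\eta/4$ on $B(y_*,r)$. Distinct points of $\mathcal Y_0$ are then more than $r$ apart.

For small $\eps$, Lemma~\ref{lem:C2} gives $\|\nabla^2F-J\|\le\eta/2$ on this ball. So $y\mapsto y-J^{-1}\nabla F(y)$ is a $\frac12$-contraction of the ball, and it moves $y_*$ by at most $C\sqrt\eps$. It has a unique fixed point $\hat y$, which satisfies $|\hat y-y_*|\le C\sqrt\eps\le r/4$. Also $|\nabla F(y)|\ge\frac\eta2|y-\hat y|$ on the ball. Outside all these balls,
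\[
|\nabla F(y)|\ge\tfrac\eta2\dist(y,\mathcal Y_0)\ge\tfrac\eta4\dist(y,\mathcal Y).
\]
Finally, $\hat y$ is a well if $J\succ0$, and otherwise it is a saddle along a negative eigenvector of $J$. Thus $F$ is $\eta'$-Morse with $\eta'=\min\{\eta/4,r/2\}$.
\end{proof}

\section{The Potts Glauber dynamics}\label{sec:potts}

The Potts measure has the form \eqref{eq:model} with $k=q$, $h=0$ and
\[
M=\sqrt\beta\,S,\qquad R=\beta\big(d^{-1}A-n^{-1}\mathbf 1\mathbf 1^T\big)\otimes I_q .
\]
We may take $L=2\beta$, and $\eps=\|R\|=\beta\lambda$. We describe points by $s=y/\sqrt\beta$. Let $\un=(1/q,\dots,1/q)$, and let $\sm(z)_a=e^{z_a}/\sum_{a'}e^{z_{a'}}$. Put $\Phi(s)=\pi_y(S)$ and $K(s)=n\Cov_{\pi_y}(S)$. Then \eqref{eq:derivs} reads
\[
\nabla F=\sqrt\beta\,\Psi(s),\qquad \Psi(s)=s-\Phi(s),\qquad \nabla^2F=\nabla\Psi(s)=I-\beta K(s).
\]
The map $\Phi$ commutes with color permutations. For $F_0$, the quantities $\Phi(s)$ and $K(s)$ are replaced by $\sm(\beta s)$ and $\Sigma(\sm(\beta s))$, where $\Sigma(p)=\operatorname{diag}(p)-pp^T$.

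\subsection{The mean-field landscape}

The following classification is classical; see~\cite{EW,Lee}. We include the short proof.

\begin{lemma}\label{lem:mf}
If $\beta\notin\cB_q$, then all critical points of $F_0$ are nondegenerate. The local minima are $\un$, if $\beta<\bs$, and $q$ points with one large coordinate, if $\beta>\bu$. Moreover $\bc\notin\cB_q$.
\end{lemma}

\begin{proof}
At a critical point, $\log s_a-\beta s_a$ does not depend on $a$. By strict concavity, $s$ has at most two distinct coordinates. At $\un$ the Hessian has eigenvalues $1$ and $1-\beta/q$.

Otherwise, $\ell$ coordinates equal $a$ and the others equal $a'<a$. With $t=\log(a/a')$, the critical point equation is $t=\beta(a-a')$, which is equivalent to $\beta=b_\ell(t)$. It implies $a'<1/\beta<a$. The eigenvalues of the Hessian are $1$, the value $1-\beta a<0$ with multiplicity $\ell-1$, the value $1-\beta a'>0$ with multiplicity $q-\ell-1$, and
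\[
1-\beta qaa'=(a-a')\,b_\ell'(t).
\]
The function $b_\ell$ is strictly convex and tends to infinity, with $b_\ell(0+)=q$ and $b_\ell'(0+)=\ell-q/2$. This proves the first two assertions; the ordered minima correspond to $\ell=1$ and $b_1'(t)>0$.

For the last, recall that $\bu<\bc<q$. It suffices to show that $b_2>\bc$ when $q\ge5$, since $b_\ell\ge b_2$ for $\ell\ge2$. With $x=e^t>1$, we have $\frac{\log x}{x-1}\ge\frac2{x+1}$, and so
\[
\tfrac12b_2(t)\ge\log\frac{x+1}2+\frac q{x+1}\ge\log q+1-\log2 .
\]
On the other hand, $\frac12\bc\le\log(q-1)+v$, where $v=(q-1)^{-1/2}\le\frac12$. The function $\log(1+v^2)-v+1-\log2$ is decreasing, and it is positive at $v=\frac12$.
\end{proof}

The functions $F_0$ depend smoothly on $\beta$, and $|\nabla F_0(y)-y|\le\sqrt\beta$. By compactness and the implicit function theorem, they are $\eta$-Morse with a common $\eta$ when $\beta$ ranges over a compact set disjoint from $\cB_q$.

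\subsection{Low temperatures}

The second part of Theorem~\ref{thm:general} requires $\eps$ to be small in terms of $\beta$. The next lemma removes this dependence for large $\beta$. It is what allows $\beta$ of order $\sqrt d$ in Theorem~\ref{thm:rrg}.

\begin{lemma}\label{lem:lowtemp}
There are $\beta_0$ and $\eps_1>0$, depending only on $q$, with the following property. If $\beta\ge\beta_0$ and $\beta\lambda\le\eps_1$, then $F$ is $\eta$-Morse for some $\eta=\eta(q,\beta)>0$. It has exactly $q$ wells, one near each vertex of the simplex.
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $q$. By Lemma~\ref{lem:BB}, $\Phi(s)=\frac1n\sum_v\E\sm(\beta s+\zeta_v)$. The matrix $K(s)$ lies between $\bar\Sigma$ and $\bar\Sigma/(1-\eps)$, where $\bar\Sigma=\frac1n\sum_v\E\,\Sigma(\sm(\beta s+\zeta_v))$. Hence
\begin{equation}\label{eq:close}
|\Phi(s)-\sm(\beta s)|+\|K(s)-\Sigma(\sm(\beta s))\|\le C\sqrt\eps .
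\end{equation}
Suppose that $s_j\le\max_as_a-\frac1{2q}$. Then $\sm(\beta s+\zeta_v)_j\le e^{-\beta/(4q)}$ unless $|\zeta_v|\ge\beta/(8q)$. Chebyshev's inequality gives
\begin{equation}\label{eq:rare}
K_{jj}(s)\le2\Phi_j(s)\le C/\beta^2 .
\end{equation}

We choose constants in this order: $\gamma$ small, $\gamma'$ much smaller, then $\beta_0$ large and $\eps_1$ small. For nonempty $I\subset[q]$, let $\un_I$ be the uniform probability vector on $I$. Define the convex set
\[
\cR_I=\big\{s:|s-\un_I|\le\gamma,\ \ \beta|s_i-s_j|\le\gamma\text{ for all }i,j\in I\big\}.
\]

\emph{Points with small gradient lie in these sets.} If $|\Psi(s)|\le\gamma'$, then $|s-\sm(\beta s)|\le2\gamma'$ by \eqref{eq:close}. Let $I=\{i:s_i\ge\max_as_a-\gamma'\}$. The coordinates of $\sm(\beta s)$ outside $I$ are at most $e^{-\beta\gamma'}\le\gamma'$, and those in $I$ differ by at most $5\gamma'$. So both $\sm(\beta s)$ and $s$ are within $C\gamma'$ of $\un_I$. For $i,j\in I$ it follows that
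\[
\beta|s_i-s_j|=\Big|\log\frac{\sm(\beta s)_i}{\sm(\beta s)_j}\Big|\le C\gamma' .
\]
Thus $s\in\cR_I$.

\emph{The Hessian on $\cR_I$.} Let $E_-$ be the space of vectors supported in $I$ with coordinate sum zero. Its orthogonal complement $E_+$ consists of the vectors that are constant on $I$. On $\cR_I$, \eqref{eq:close} shows that $K(s)$ is within $C(\gamma+\sqrt\eps)$ of $\Sigma(\un_I)$, which acts as $1/|I|$ on $E_-$. Hence, as a quadratic form, $\nabla\Psi\le1-\beta/(2q)\le-1$ on $E_-$. A vector of $E_+$ is a multiple of $\mathbf 1$ plus a vector supported outside $I$, and $K(s)\mathbf 1=0$. So \eqref{eq:rare} gives $\nabla\Psi\ge1-C/\beta\ge\frac12$ on $E_+$.

For $s,s'\in\cR_I$, write $s-s'=v_++v_-$ with $v_\pm\in E_\pm$. Integrate $\nabla\Psi$ along the segment from $s'$ to $s$. The cross terms cancel by symmetry of the Hessian, and we obtain
\[
(\Psi(s)-\Psi(s'))\cdot(v_+-v_-)\ge\tfrac12|s-s'|^2 .
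\]
Hence $|\Psi(s)-\Psi(s')|\ge\frac12|s-s'|$ on $\cR_I$.

\emph{The critical points.} By symmetry and \eqref{eq:close}, $\Phi$ maps $\{s\in E_+:|s-\un_I|\le\gamma/2\}$ into itself. By Brouwer's theorem, $\Psi$ has a zero in this set, and it is the only zero in $\cR_I$. The ball of radius $\gamma/(2\beta)$ around it lies in $\cR_I$. This zero is a well if $|I|=1$, and a saddle otherwise. Outside the sets $\cR_I$ we have $|\Psi(s)|\ge\max\{\gamma',|s|-1\}$. These bounds verify Definition~\ref{def:morse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expander}]
For $\beta\ge\beta_0$, apply Lemma~\ref{lem:lowtemp} and the first part of Theorem~\ref{thm:general}. The remaining values of $\beta$ form a compact set disjoint from $\cB_q$. For these, apply Lemma~\ref{lem:mf} and both parts of Theorem~\ref{thm:general}. The set of wells is invariant under color permutations, and each well is close to a unique well of $F_0$. This gives the stated action on the phases.
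\end{proof}

\subsection{The weights of product initializations}

For an initial law $\nu$, write $w_i(\nu)=\sum_x\nu(x)w_i(x)$. Taking $t=n^3$ in \eqref{eq:main} gives
\begin{equation}\label{eq:w}
w_i(\nu)=\nu P^{n^3}(\Omega_i)+O(e^{-cn}).
\end{equation}
With $\nu=\pi_\beta$, we see that $\pi_\beta$ is within $O(e^{-cn})$ of $\sum_i\pi_\beta(\Omega_i)\pi_\beta(\cdot\mid\Omega_i)$. So for every $\nu$ and all $t\le e^{cn}$,
\begin{equation}\label{eq:dichotomy}
\|\nu P^t-\pi_\beta\|_\TV=\frac12\sum_i|w_i(\nu)-\pi_\beta(\Omega_i)|+O\big(e^{-ct/(n\log n)}+e^{-cn}\big).
\end{equation}
To compute the weights away from the saddles, a crude comparison with the mean-field flow
\begin{equation}\label{eq:ode}
\dot s=\sm(\beta s)-s
\end{equation}
is enough. Up to scaling, this is the gradient flow of $F_0$.

\begin{lemma}\label{lem:ode}
Let $\beta\le q$ and $T,\gamma>0$, and let $\eps$ be small enough in terms of $q,T,\gamma$. Let $s(\cdot)$ solve \eqref{eq:ode} with $s(0)=S(\sigma_0)$. Then for every $\sigma_0$, with probability $1-e^{-cn}$,
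\[
|S(\sigma_j)-s(j/n)|\le\gamma\qquad\text{for all }j\le Tn .
\]
\end{lemma}

\begin{proof}
The new color at $v$ has law $\sm(\beta S+(RX)_v)$, and $\frac1n\sum_v|(RX)_v|\le\eps$. Since $\sm$ is $1$-Lipschitz, the expected increment of $S$ is within $\eps/n$ of $(\sm(\beta S)-S)/n$. The increments are $O(1/n)$. By the Azuma--Hoeffding inequality, the martingale part stays below any fixed constant for $Tn$ steps, except with probability $e^{-cn}$. Gronwall's inequality concludes the proof.
\end{proof}

Let $s_*$ be a nondegenerate local minimum of $F_0$, and let $r$ be small. The flow \eqref{eq:ode} preserves $B(s_*,r)$, and maps it into $B(s_*,r/2)$ in bounded time. Apply Lemma~\ref{lem:ode} with $\gamma=r/2$ on consecutive time intervals. For small $\eps$ we obtain
\begin{equation}\label{eq:trap}
|S(\sigma_0)-s_*|\le r\quad\Longrightarrow\quad \Pp\big(|S(\sigma_t)-s_*|\le2r\text{ for all }t\le e^{cn}\big)\ge1-e^{-cn}.
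\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
If $\nu$ is invariant under color permutations, then by \eqref{eq:w} its $q$ ordered weights agree up to $O(e^{-cn})$. The same holds for $\pi_\beta$. For $\beta>\bs$ there is no other phase, so item 4 follows from \eqref{eq:dichotomy}. For $\beta\in(\bu,\bs)$, the same observation shows that the leading term of \eqref{eq:dichotomy} is $|W(m)-\pi_\beta(\Omega_\dis)|+O(e^{-cn})$, where $W(m)=w_\dis(\hat\nu(m))$.

All choices below are uniform over the compact set of admissible $\beta\in(\bu,\bs)$. Take $\delta'\le\delta$ with $[m_*-\delta',m_*+\delta']\subset(1/q,1)$. Decreasing $\eta$ if necessary, take $r$ so small that the ball of radius $2r$ around each mean-field minimum meets no phase of another well.

Under $\hat\nu(m)$, given the chosen color, $S$ concentrates exponentially at a permutation of $(m,\frac{1-m}{q-1},\dots,\frac{1-m}{q-1})$. The flow \eqref{eq:ode} preserves this line. On it, the first coordinate $m>1/q$ increases exactly when $b_1(t)<\beta$, where $e^t=(q-1)m/(1-m)$. So the flow converges to $\un$ if $m<m_*$, and to an ordered minimum if $m>m_*$. When $|m-m_*|\ge\delta'$, it comes within $r/2$ of its limit in bounded time. Lemma~\ref{lem:ode}, \eqref{eq:trap} and \eqref{eq:w} now give
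\begin{equation}\label{eq:W}
W(m)\ge1-e^{-cn}\ \text{ for }m\le m_*-\delta',\qquad W(m)\le e^{-cn}\ \text{ for }m\ge m_*+\delta' .
\end{equation}

The function $W$ is a polynomial in $m$. By the intermediate value theorem, there is $m_G$ within $\delta'$ of $m_*$ with $|W(m_G)-\pi_\beta(\Omega_\dis)|\le e^{-cn}$. By Pinsker's inequality,
\[
\|\hat\nu(m)-\hat\nu(m_G)\|_\TV=O(\sqrt n\,|m-m_G|).
\]
This proves item 2.

Finally, $\pi_\beta$ is pointwise within a factor $e^{\eps n}$ of the mean-field measure obtained by setting $R=0$. Under the latter, $S$ satisfies a large deviation principle. Its minimizer is $\un$ for $\beta<\bc$, and its minimizers are the $q$ ordered points for $\beta>\bc$~\cite{EW}. For small $\eps$ it follows that $\pi_\beta(\Omega_\dis)=1-O(e^{-cn})$ if $\beta\le\bc-\delta$, and $\pi_\beta(\Omega_\dis)=O(e^{-cn})$ if $\beta\ge\bc+\delta$. Together with \eqref{eq:W} and \eqref{eq:dichotomy}, this proves items 1 and 3. It also proves the converse, since the distance to stationarity is nonincreasing in time.
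\end{proof}

\subsection{Proof of Theorem~\ref{thm:rrg}}

We use two known facts about random $d$-regular graphs, each holding with probability $1-o(1)$. First, $\lambda\le3/\sqrt d$~\cite{Fri}. Second, under $\pi_\beta$ the vector $S$ converges in probability to $\un$ if $\beta<\bc(d)$, and is bounded away from $\un$ with probability $1-o(1)$ if $\beta>\bc(d)$~\cite{GSVY,CGGRSV}.

\begin{proof}[Proof of Theorem~\ref{thm:rrg}]
Decrease $\delta$ so that $\dist(\bc,\cB_q)\ge2\delta$, and take $d_0$ so large that $|\bc(d)-\bc|\le\delta$ for $d\ge d_0$. Let $c_0=\eps_0/3$. For large $d_0$, items 2 and 4 follow from Theorem~\ref{thm:product}.

For items 1 and 3, we have $\beta\le q-\delta$. By symmetry, $\un$ is a critical point of $F$. The Hessian of $F_0$ there is at least $\delta/q$. By Lemma~\ref{lem:C2}, $\un$ is a well of $F$ for some $\eta=\eta(q,\delta)$ once $d_0$ is large. Let $\Omega_\dis$ be its phase, and apply \eqref{eq:trap} with $r=\eta/(4\sqrt\beta)$. It shows that from the uniform initialization, the chain stays in $\Omega_\dis$ for $e^{cn}$ steps with probability $1-e^{-cn}$. By \eqref{eq:quasi}, its law is within $o(1)$ of $\pi_\beta(\cdot\mid\Omega_\dis)$ for all $Cn\log n\le t\le e^{cn}$.

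If $\beta<\bc(d)$, then $\pi_\beta(\Omega_\dis)=1-o(1)$, which gives item 1. By Lemma~\ref{lem:well}, $S$ converges in probability to $\un$ under $\pi_\beta(\cdot\mid\Omega_\dis)$. So if $\beta>\bc(d)$, this measure is at distance $1-o(1)$ from $\pi_\beta$, which gives item 3.
\end{proof}

\end{document}
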